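\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Td}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}
\parindent=0pt
\title{Channels of energy for waves with a non radial potential}
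\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the energy left outside a light cone by solutions of the wave equation with a short range potential, in dimension $d\ge3$ and without symmetry. We prove that non radiative solutions are polynomials in time, and that the exterior energy controls the data modulo a finite dimensional space (with an arbitrarily small loss in even dimension). We determine exactly when this space is trivial. This gives a channel of energy estimate around every stationary solution of the energy critical wave equation. We also construct a smooth, compactly supported, nonnegative potential for which the space is not trivial. In dimension three, its scattering matrix has no canonical Wiener--Hopf factorization, so that Newton's Jost function need not exist.
\end{abstract}
\subjclass[2020]{35L05, 35B40, 35P25, 47A68}
\keywords{wave equation with potential, channel of energy, non radiative solution, Jost function}
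\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{General results about non radiative waves}

Throughout this article, $d\ge 3$ and $u$ solves
\begin{equation}\label{eq:w}
\begin{cases}
\partial_{tt}u+Hu=0,\qquad H=-\Delta+V,\\
(u,\partial_tu)|_{t=0}=\bu\in \dot H^1\times L^2(\R^d),
\end{cases}
\end{equation}
where $V$ is a real measurable function such that
\begin{equation}\label{eq:V}
|V(x)|\le C\jx^{-2-\eta}\quad\text{for some }\eta>0.
\end{equation}
Given a vertex $x_0\in\R^d$ and $R\ge0$, the exterior energy is
\[
E_{ext,R}(u;x_0)=\sum_\pm\lim_{t\to\pm\infty}\int_{|x-x_0|>|t|+R}|\nabla_{t,x}u|^2dx
\]
(the limits exist, see Section \ref{s:main}). We call $u$ \emph{non radiative at $x_0$} if $E_{ext,0}(u;x_0)=0$. We want to describe these solutions, and to bound the distance to them by the exterior energy.

Such bounds are the linear input of the channel of energy method. For $V=0$ and $d$ odd, $E_{ext,0}$ is the square of the energy norm \cite{DKM12}. For $d$ even it does not control this norm \cite{CKS}. Duyckaerts, Kenig and Merle \cite{DKM20} treated the linearization of the energy critical equation at its ground state, for $d$ odd. There the non radiative solutions are the $A+tB$ with $HA=HB=0$, and the resulting bound is a key step in the radial soliton resolution \cite{DKM23}. The argument uses the spherical symmetry of the potential. To our knowledge, the problem has remained open for non radial potentials, such as those coming from excited states.

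\bigskip

We need two definitions. The first one lets us handle all dimensions at once.

\begin{definition}
A number $a$ is \emph{admissible} if $0<a<\frac12\min(1,\eta)$, or if $a=0$ and $d$ is odd. We set $\Ec_a=\dot H^{1-a}\times\dot H^{-a}(\R^d)$ and
\[
\Eb_0(u;x_0)=E_{ext,0}(u;x_0),\qquad \Eb_a(u;x_0)=2a\int_0^\infty E_{ext,R}(u;x_0)R^{2a-1}dR\quad(a>0).
\]
\end{definition}

\begin{definition}
A \emph{chain at $x_0$} is a sequence $(p_i)_{i\ge0}$ in $H^2_{loc}(\R^d\setminus\{x_0\})$, with finitely many nonzero terms, such that
\begin{equation}\label{eq:chain}
|x-x_0|^{i+a-1}p_i\in L^2(\R^d),\qquad Hp_i=-(i+1)(i+2)p_{i+2}\quad\text{in }\R^d\setminus\{x_0\}.
\end{equation}
We denote by $P_a(x_0)$ the space of the pairs $(p_0,p_1)$ which start a chain.
\end{definition}

The equations in \eqref{eq:chain} say that $\sum t^ip_i(x)$ solves the wave equation for $x\ne x_0$. The $p_i$ may have poles at $x_0$.

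\begin{thm}[Non radiative waves are polynomials in time]\label{th:main}
Let $a$ be admissible and $x_0\in\R^d$.

1) (Exterior energy bound) $P_a(x_0)$ is a finite dimensional subspace of $\Ec_a$. There is a constant $C$ such that every solution of \eqref{eq:w} with $\Eb_a(u;x_0)<\infty$ has $\bu\in\Ec_a$ and
\begin{equation}\label{eq:bound}
\dist_{\Ec_a}\big(\bu,P_a(x_0)\big)^2\le C\,\Eb_a(u;x_0).
\end{equation}
If $a=0$, the two sides are equivalent.

2) (Classification) If $u$ is non radiative at $x_0$, there is a chain such that
\[
u(t,x)=\sum_i t^ip_i(x)\qquad\text{for }|x-x_0|>|t|.
\]
If $d$ is odd, the data of the non radiative solutions are exactly the elements of $P_0(x_0)$.
\end{thm}

For $V=0$, polynomials in time appear as the non radiative waves outside a \emph{shifted} cone $|x|>|t|+R$, $R>0$. This was shown in odd dimension by Kenig, Lawrie, Liu and Schlag \cite{KLLS} for radial data, and by C\^ote and Laurent \cite{CL} in general; see also \cite{LSW}, and \cite{CDKM2,CL2} for nonlinear versions. In even dimension, bounds with a logarithmic loss were obtained in \cite{CDKM1} for radial data near the ground state, in norms different from ours.

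Whether $P_a(x_0)$ is trivial can be read on the equation $H\varphi=0$.

\begin{thm}\label{th:crit}
Let $a$ be admissible and $x_0\in\R^d$. The following are equivalent.
\begin{enumerate}
\item $P_a(x_0)=\{0\}$.
\item There is $C$ such that $\|\bu\|_{\Ec_a}^2\le C\,\Eb_a(u;x_0)$ for all solutions of \eqref{eq:w}.
\item For every integer $m\ge-1$, the only $\varphi\in H^2_{loc}(\R^d)$ such that
\begin{equation}\label{eq:phi}
H\varphi=0,\qquad\int_{\R^d}\frac{|\varphi(x)|^2}{|x-x_0|^{2m+1+d}}\,dx<\infty
\end{equation}
is $\varphi=0$.
\end{enumerate}
\end{thm}

For $m=-1$, \eqref{eq:phi} describes the eigenfunctions and resonances at zero energy. For $m\ge0$, it describes solutions which grow at most like $|x|^m$ and vanish at $x_0$ to order $m+1$. This second obstruction depends on the vertex. For instance, let $d=3$, $V\in C_c^\infty$, and assume that $H$ has no zero energy state but that the bounded solution of $H\varphi=0$ vanishes at $x_0$. Then the Green function $G(\cdot,x_0)$ of $H$ is in $L^2$, and $tG(x,x_0)$ is non radiative.

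\subsection{Radial potentials and solitons}

The solutions $A+tB$ mentioned above correspond to
\[
Z_a=\big\{(A,B)\in H^2_{loc}(\R^d)^2:\ HA=HB=0,\ |x|^{a-1}A\in L^2,\ |x|^aB\in L^2\big\},
\]
which is contained in $P_a(x_0)$ for every $x_0$. For $a=0$ the last two conditions mean that $(A,B)\in\dot H^1\times L^2$.

\begin{thm}\label{th:two}
Let $a$ be admissible.

1) If $V$ is radial about $x_0$, then $P_a(x_0)=Z_a$.

2) For any $V$ satisfying \eqref{eq:V} and any $x_0\ne x_1$, one has $P_a(x_0)\cap P_a(x_1)=Z_a$. There is $C$ such that, for all solutions of \eqref{eq:w},
\begin{equation}\label{eq:two}
\dist_{\Ec_a}(\bu,Z_a)^2\le C\big(\Eb_a(u;x_0)+\Eb_a(u;x_1)\big).
\end{equation}
\end{thm}

Part 1), with $a=0$, contains the bound of \cite{DKM20} for the ground state at rest. Now let $Q\in\dot H^1(\R^d)$ be any solution of $-\Delta Q=|Q|^{\frac4{d-2}}Q$. By elliptic regularity and the Kelvin transform, $|Q|\lesssim\jx^{2-d}$ (see \cite[Section 3]{DKM16}). So the linearized potential satisfies \eqref{eq:V} with $\eta=2$, and we obtain:

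\begin{cor}
Estimate \eqref{eq:two} holds for $H=-\Delta-\frac{d+2}{d-2}|Q|^{\frac4{d-2}}$, for every such $Q$, with no symmetry or nondegeneracy assumption.
\end{cor}

Around non radial states, exterior energy bounds have been used to detect the exponentially growing modes \cite{DKM16,JLSX}, most recently in \cite{CHS}. Estimate \eqref{eq:two} applies to all data. We do not know whether, for every $Q$, one well chosen vertex is enough.

\subsection{Nonnegative potentials and the Jost function}

Alexakis and Shao \cite{AS} showed that decaying non radiative waves vanish when the potential is small or suitably monotone. One might hope that $V\ge0$ is sufficient, since $H$ then has neither eigenvalue nor zero resonance. This is false.

\begin{thm}\label{th:ex}
For every $d\ge3$, there is $V\in C_c^\infty(\R^d)$, $V\ge0$, such that \eqref{eq:phi} has a nonzero solution with $x_0=0$ and $m=1$. Thus the estimate in Theorem \ref{th:crit}\,(2) fails at $x_0=0$. If $d$ is odd, \eqref{eq:w} has a nonzero solution which is non radiative at $0$.
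\end{thm}

This has a consequence in inverse scattering. Let $d=3$ and let $S(\lambda)$, $\lambda\in\R$, be the scattering matrix of $H$, acting on $L^2(\mathbb S^2)$. A \emph{canonical factorization} is an identity $S=S_+S_-$ or $S=S_-S_+$, where $S_\pm$ and $S_\pm^{-1}$ extend to bounded holomorphic functions on $\{\pm\operatorname{Im}\lambda>0\}$. In the absence of bound states, Newton's three dimensional Jost function \cite{N80,N89}, on which his Gel'fand--Levitan method rests, provides such a factorization. It exists for small potentials. Aktosun and van der Mee \cite{AvdM} gave conditions for the existence of a Wiener--Hopf factorization, whose partial indices may a priori be nonzero. As far as we know, it was not decided whether the absence of bound states forces these indices to vanish.

\begin{cor}\label{cor:jost}
Let $d=3$ and $V\in C_c^\infty$, $V\ge0$. If \eqref{eq:phi} has a nonzero solution with $x_0=0$, then $S$ has no canonical factorization. In particular, this is the case for the potential of Theorem \ref{th:ex}.
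\end{cor}

\subsection{Outline and organisation of the paper}

We start from two ideas of C\^ote and Laurent \cite{CL}. The exterior energy of a free wave is the norm, on a half line, of a Radon type transform of its data. And the waves which this transform does not see are polynomials in time.

In \cite{CL}, the second fact comes from dilation invariance, which a potential destroys. What survives is that multiplication by $V(x)$ does not change the degree in $t$. We use the first fact to build an operator $K$ which solves $\Box w=F$ without radiation, and we show that $K$ does not raise the degree either. Hence the compact operator $VK$ leaves invariant an increasing family of spaces of polynomials, whose union is dense. Its eigenvectors for nonzero eigenvalues must lie in one of them. The reduction to a compact perturbation is as in \cite{DKM20}, and the last argument is in the spirit of Ringrose's triangular forms \cite{Ri}.

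\bigskip

Section \ref{s:free} constructs $K$, and Section \ref{s:ell} gathers the elliptic theory. Theorems \ref{th:main}, \ref{th:crit} and \ref{th:two} are proved in Section \ref{s:main}. Section \ref{s:ex} contains the proofs of Theorem \ref{th:ex} and Corollary \ref{cor:jost}. An inequality for the Hilbert transform, needed for $d$ even, is left to the appendix.

Since \eqref{eq:V} is invariant under translations, we take $x_0=0$ unless stated otherwise, and drop it from the notation. We write $r=|x|$, $\Box=\partial_{tt}-\Delta$ and $\Gamma=\{(t,x):|x|>|t|\}$. The number $a$ is admissible and fixed. Functions may be complex valued.

\section{The exterior energy of free waves}\label{s:free}

\subsection{Homogeneous equation}

Let $S_0\bv$ be the free wave with data $\bv=(v_0,v_1)$. The operator $\Td$ of \cite{CL} is defined, for $(s,\omega)\in\R\times\Sph$, by
\begin{equation}\label{eq:T}
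\mathcal F_{s\to\nu}(\Td v)(\nu,\omega)=c_0|\nu|^{\frac{d-1}2}e^{-i\tau\sgn\nu}\,\hat v(\nu\omega),
\end{equation}
where $\tau=\frac{d-1}4\pi$ and $c_0=(2(2\pi)^{d-1})^{-1/2}$. Put $\mathcal R^\pm\bv=\partial_s\Td v_0\mp\Td v_1$. By \cite[Corollary 1.3]{CL}, for $\bv\in\Ec_0$ and $R\in\R$,
\begin{equation}\label{eq:CL}
\lim_{t\to\pm\infty}\int_{|x|>|t|+R}|\nabla_{t,x}S_0\bv|^2dx=\|\mathcal R^\pm\bv\|^2_{L^2((R,\infty)\times\Sph)}.
\end{equation}
Let $Jg(s,\omega)=g(-s,-\omega)$, and let $M$ be the Fourier multiplier $e^{2i\tau\sgn\nu}$. Up to a sign, $M$ is the identity if $d$ is odd, and the Hilbert transform in $s$ if $d$ is even. Formula \eqref{eq:T} gives $J\Td=M\Td$. Together with Plancherel's theorem, it yields
\begin{equation}\label{eq:sym}
J\mathcal R^-\bv=-M\mathcal R^+\bv,\qquad \|\mathcal R^+\bv\|_{L^2(\Sph,\dot H^{-a}(\R))}=\|\bv\|_{\Ec_a}.
\end{equation}

\begin{prop}\label{p:free}
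If $\bv\in\Ec_0$ and $\Eb_a(S_0\bv)<\infty$, then $\bv\in\Ec_a$ and $\|\bv\|_{\Ec_a}^2\lesssim\Eb_a(S_0\bv)$.
\end{prop}

\begin{proof}
Let $G=\mathcal R^+\bv$. By \eqref{eq:CL}, \eqref{eq:sym} and Fubini's theorem,
\[
\Eb_a(S_0\bv)=\int_{s>0}s^{2a}|G|^2dsd\omega+\int_{s<0}|s|^{2a}|MG|^2dsd\omega.
\]
This controls $\||s|^aG\|_{L^2}^2$: it is obvious for $d$ odd, and it is Lemma \ref{l:hilb} for $d$ even. As $0\le a<1/2$, the dual form of Hardy's inequality gives $\|G\|_{\dot H^{-a}(\R)}\lesssim\||s|^aG\|_{L^2(\R)}$ for each $\omega$. We conclude by \eqref{eq:sym}.
\end{proof}

\subsection{Inhomogeneous equation}

A finite energy solution $w$ of $\Box w=F\in L^1(\R,L^2)$ is asymptotic in energy to free waves $S_0\bv^\pm$ as $t\to\pm\infty$. Let $\Gc w$ be the restriction to $s>0$ of $(\mathcal R^+\bv^+,\mathcal R^-\bv^-)$. It is linear in $w$, and by \eqref{eq:CL},
\[
\Eb_a(w)=\|\Gc w\|_X^2,\qquad X=L^2\big((0,\infty)\times\Sph,s^{2a}dsd\omega\big)^2.
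\]
By Proposition \ref{p:free}, there is a bounded linear map $\Lambda:X\to\Ec_a$ such that
\begin{equation}\label{eq:Lambda}
\Lambda\Gc S_0\bv=\bv\qquad\text{whenever }\bv\in\Ec_0\text{ and }\Gc S_0\bv\in X.
\end{equation}
Indeed, \eqref{eq:Lambda} defines $\Lambda$ on a subspace of $X$. We extend it to the closure by continuity, and by $0$ on the orthogonal complement.

Our source terms will belong to the Hilbert space
\[
Y=L^2\big(\Gamma,\jx^{1+\eta}dtdx\big),
\]
whose elements are extended by $0$ outside $\Gamma$. Since $|t|<|x|$ on $\Gamma$ and $a<\eta/2$, the Cauchy--Schwarz inequality gives $\int\|\jx^aF(t)\|_{L^2}dt\lesssim\|F\|_Y$.

Let $DF$ be the solution of $\Box w=F$ with zero data. By finite speed of propagation, $E_{ext,R}(DF)^{1/2}\lesssim\int\|F(t)\|_{L^2(r>R)}dt$. Minkowski's inequality then gives
\[
\|\Gc DF\|_X\lesssim\int\|r^aF(t)\|_{L^2}dt\lesssim\|F\|_Y .
\]
We can therefore define, for $F\in Y$,
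\[
KF=DF-S_0\Lambda\Gc DF,\qquad \Ac F=\one_\Gamma V\,KF.
\]
The Cauchy data of $KF$ at $t=0$ have norm $\lesssim\|F\|_Y$ in $\Ec_a$.

\begin{lem}\label{l:K}
1) If $w$ is a finite energy solution of $\Box w=F\in Y$ and $\Eb_a(w)<\infty$, then
\begin{equation}\label{eq:rep}
w=KF+S_0\Lambda\Gc w.
\end{equation}
2) One has $\|\one_\Gamma Vw\|_Y\lesssim\sup_t\|\jx^{-1}w(t)\|_{L^2}$ for any function $w$. The maps $\Ac:Y\to Y$ and $\bv\mapsto\one_\Gamma VS_0\bv:\Ec_a\to Y$ are compact.
\end{lem}

\begin{proof}
1) Write $w=S_0\bv+DF$. Then $\Gc S_0\bv=\Gc w-\Gc DF$ is in $X$, and we apply \eqref{eq:Lambda}.

2) By \eqref{eq:V}, for $\rho\ge0$,
\begin{equation}\label{eq:tail}
\|\one_{\Gamma\cap\{r>\rho\}}Vw\|_Y^2\lesssim\langle\rho\rangle^{-\eta/2}\int\langle t\rangle^{-1-\eta/2}\|\jx^{-1}w(t)\|_{L^2}^2dt .
\end{equation}
This proves the first claim. Let now $w=KF$ or $w=S_0\bv$, with $F$ or $\bv$ in the unit ball. Then $(w,\partial_tw)$ is bounded in $L^\infty(\R,\Ec_0+\Ec_a)$. By Hardy's inequality, $\|\jx^{-1}w(t)\|_{L^2}$ is bounded. By the theorems of Rellich and Ascoli, these $w$ form a relatively compact set of $L^2_{loc}(\R^{1+d})$. As $\Gamma\cap\{r\le\rho\}$ is bounded, compactness follows from \eqref{eq:tail}.
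\end{proof}

\section{The operator $H$ on weighted spaces}\label{s:ell}

The first two lemmas are instances of a classical theory (see \cite{LM}). We give the short proofs. For $b\in\R$, let
\[
L_b=\{f:r^{b+1}f\in L^2\},\qquad W_b=\{p\in H^2_{loc}(\R^d\setminus\{0\}):r^{b-1+j}\nabla^jp\in L^2,\ j=0,1,2\}.
\]
The space $C_c^\infty(\R^d\setminus\{0\})$ is dense in $W_b$, and $W_{b+2}\subset L_b$. By the interior elliptic estimate on dyadic annuli, $r^{b-1}p\in L^2$ and $\Delta p\in L_b$ imply $p\in W_b$. In particular, the terms of a chain satisfy $p_i\in W_{i+a}$. Let
\[
\nu_l=l+\tfrac{d-2}2,\qquad \Sigma=\{\pm\nu_l:l=0,1,2,\dots\}.
\]
Since $a$ is admissible, $k+a\notin\Sigma$ for every integer $k$.

\begin{lem}\label{l:lap}
If $b\notin\Sigma$, then $-\Delta:W_b\to L_b$ is an isomorphism. If $b,b'$ lie in the same component of $\R\setminus\Sigma$, the two inverses agree on $L_b\cap L_{b'}$.
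\end{lem}

\begin{proof}
Write $r=e^\sigma$, $p=r^{-\frac{d-2}2}q$ and $f=r^{-\frac{d+2}2}g$. Then $p\in W_b$ means $e^{b\sigma}q\in H^2(\R\times\Sph)$, and $f\in L_b$ means $e^{b\sigma}g\in L^2(\R\times\Sph)$. On spherical harmonics of degree $l$, the equation $-\Delta p=f$ reads $(-\partial_\sigma^2+\nu_l^2)q=g$. After conjugation by $e^{b\sigma}$, the symbol is $(\xi+ib)^2+\nu_l^2$, whose modulus is comparable to $1+\xi^2+\nu_l^2$ when $b\notin\Sigma$. This gives the first claim. By a shift of contour, the convolution kernel of the inverse is unchanged as long as $b$ does not cross $\pm\nu_l$.
\end{proof}

Let $N_b=\{p\in W_b:Hp=0\text{ in }\R^d\setminus\{0\}\}$.

\begin{lem}\label{l:H}
If $b\notin\Sigma$, then $H:W_b\to L_b$ is Fredholm of index $0$, and $\dim N_b=\dim N_{-b}$. The space $N_b$ only depends on the component of $\R\setminus\Sigma$ containing $b$.
\end{lem}

\begin{proof}
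We have $r^2|V|\lesssim\min(r^2,r^{-\eta})$, so $V:W_b\to L_b$ is compact and $H$ has index $0$. The annihilator of its range consists of the $\varphi$ such that $r^{-b-1}\varphi\in L^2$ and $H\varphi=0$ away from $0$. This is $N_{-b}$.

If $p\in N_b$, then $Vp\in L_{b'}$ for $|b'-b|\le\min(2,\eta)$. If moreover $b'$ is in the component of $b$, Lemma \ref{l:lap} gives $p\in W_{b'}$. We reach the whole component by iteration.
\end{proof}

We also record some properties of polynomials. Fix a smooth function $\zeta$, equal to $0$ for $r\le1$ and to $1$ for $r\ge2$.

\begin{lem}\label{l:poly}
Let $P=\sum t^ip_i$ be a finite sum with $p_i\in W_{i+a}$.

1) $(p_0,p_1)\in\Ec_a$, and $\int_{r>|t|}|\nabla_{t,x}P|^2dx\to0$ as $t\to\pm\infty$.

2) If $a>0$, then $\bv_\delta=\zeta(\cdot/\delta)(p_0,p_1)$ is in $\Ec_0$, and $\delta^a\|\bv_\delta\|_{\Ec_0}\to0$ as $\delta\to0$.
\end{lem}

\begin{proof}
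The first claim follows from the inequality $\|f\|_{\dot H^{-a}}\lesssim\|r^af\|_{L^2}$ applied to $\nabla p_0$ and $p_1$, and from density. Let
\[
e=\sum_i\big(r^{2i}|\nabla p_i|^2+r^{2i-2}|p_i|^2\big),
\]
so that $r^{2a}e\in L^1$. On $\Gamma$ we have $|\nabla_{t,x}P|^2\lesssim e$, which gives the limit in 1). Finally $\delta^{2a}\|\bv_\delta\|_{\Ec_0}^2\lesssim\int_{r>\delta}(\delta/r)^{2a}\,r^{2a}e\,dx$, which tends to $0$ by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{th:main} and consequences}\label{s:main}

Let $u$ solve \eqref{eq:w}, and let $\tilde u$ be the solution of $\Box\tilde u=-\one_\Gamma V\tilde u$ with the same data. By Hardy's inequality, $\|Vf\|_{L^2(r>|t|)}\lesssim\langle t\rangle^{-1-\eta}\|\nabla f\|_{L^2}$. So Gronwall's lemma gives
\begin{equation}\label{eq:tilde}
\sup_t\|\nabla_{t,x}\tilde u(t)\|_{L^2}\lesssim\|\bu\|_{\Ec_0},
\end{equation}
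and $\Box\tilde u\in Y$ by Lemma \ref{l:K}. By finite speed of propagation, $u=\tilde u$ on $\Gamma$. In particular, the limits defining $E_{ext,R}(u)$ exist, and $E_{ext,R}(u)=E_{ext,R}(\tilde u)\lesssim\|\bu\|_{\Ec_0}^2$.

\begin{proof}[Proof of Theorem \ref{th:main}]
Through the change of variable $y=t/r$, we identify $Y$ with the space of $L^2((-1,1),dy)$ valued functions which are square integrable for the measure $r\jx^{1+\eta}dx$. Let $Y_N$ be the closed subspace of those whose values are polynomials in $y$ of degree less than $N$, and let $\Pi_N$ be the orthogonal projection onto $Y_N$. Then $\Pi_N\to1$ strongly as $N\to\infty$.

\bigskip

\emph{Step 1: $K$ does not raise the degree in $t$.}

Let $F=\one_\Gamma\sum_{i<N}t^if_i(x)\in Y_N$. All norms on polynomials of degree less than $N$ are equivalent, so $\int r^{2i+1}\jx^{1+\eta}|f_i|^2dx<\infty$. Hence $f_i\in L_{i+a}$. By Lemma \ref{l:lap} and downward induction, there are unique $p_i\in W_{i+a}$, with $p_i=0$ for $i\ge N$, such that
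\begin{equation}\label{eq:pi}
-\Delta p_i=f_i-(i+1)(i+2)p_{i+2}.
\end{equation}
Thus $P=\sum t^ip_i$ satisfies $\Box P=F$ in $\Gamma$. We claim that
\begin{equation}\label{eq:KP}
KF=P\quad\text{on }\Gamma.
\end{equation}

If $a=0$, let $w$ solve $\Box w=F$ with data $(p_0,p_1)\in\Ec_0$. By finite speed of propagation, $w=P$ on $\Gamma$. Then $\Gc w=0$ by Lemma \ref{l:poly}, and \eqref{eq:rep} gives $w=KF$.

If $a>0$, let $w_\delta$ solve $\Box w_\delta=F$ with data $\bv_\delta$. Then $w_\delta=P$ for $r>|t|+2\delta$, so $E_{ext,R}(w_\delta)=0$ for $R\ge2\delta$. By the energy estimate and Lemma \ref{l:poly},
\[
\Eb_a(w_\delta)\lesssim\delta^{2a}\big(\|\bv_\delta\|_{\Ec_0}^2+\|F\|_Y^2\big)\longrightarrow0 .
\]
By \eqref{eq:rep}, $w_\delta\to KF$ in $L^2_{loc}$, and \eqref{eq:KP} follows.

As $V$ does not depend on $t$, we deduce that $\Ac Y_N\subset Y_N$ for every $N$.

\bigskip

\emph{Step 2: The kernel of $1+\Ac$ is made of polynomials.}

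Since $\Ac$ is compact and $\Pi_N\to1$ strongly, we can fix $N$ such that $\|(1-\Pi_N)\Ac\|<1$. Let $F=-\Ac F$. By Step 1, $(1-\Pi_N)\Ac\Pi_N=0$, so that
\[
(1-\Pi_N)F=-(1-\Pi_N)\Ac(1-\Pi_N)F .
\]
Therefore $(1-\Pi_N)F=0$, that is $F\in Y_N$.

\bigskip

\emph{Step 3: Identification of the kernel with $P_a$.}

Let $F\in\ker(1+\Ac)$, and let $P=\sum t^ip_i$ be given by Steps 1 and 2. On $\Gamma$ we have $\Box P=F=-VP$, so $(p_i)$ is a chain. The data of $KF$ coincide with $(p_0,p_1)$ away from the origin. They coincide everywhere, since no nonzero element of $\Ec_a$ is supported at a point.

Conversely, let $(p_i)$ be a chain, $P=\sum t^ip_i$ and $F=-\one_\Gamma VP$. Then $F\in Y$, because $\jx^{-3-\eta}r^{2i+1}\lesssim r^{2i+2a-2}$. The $p_i$ solve \eqref{eq:pi} with $f_i=-Vp_i$. By uniqueness and \eqref{eq:KP}, $KF=P$ on $\Gamma$, and so $F=-\Ac F$.

Hence $P_a$ is the set of the data of $KF$ for $F\in\ker(1+\Ac)$. In particular, it is a finite dimensional subspace of $\Ec_a$.

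\bigskip

\emph{Step 4: The exterior energy bound.}

Assume $\Eb_a(u)<\infty$. Let $F=-\one_\Gamma V\tilde u\in Y$ and $\bv=\Lambda\Gc\tilde u$, so that $\|\bv\|_{\Ec_a}^2\lesssim\Eb_a(u)$. By \eqref{eq:rep}, $\tilde u=KF+S_0\bv$. Therefore $\bu\in\Ec_a$ and
\[
(1+\Ac)F=-\one_\Gamma VS_0\bv .
\]
The range of $1+\Ac$ is closed. So there is $F_0\in\ker(1+\Ac)$ such that $\|F-F_0\|_Y\lesssim\|\bv\|_{\Ec_a}$. Taking Cauchy data in the identity $\tilde u-KF_0=K(F-F_0)+S_0\bv$, and using Step 3, we get \eqref{eq:bound}.

\bigskip

\emph{Step 5: Conclusion.}

If $u$ is non radiative, then $\Eb_a(u)=0$ and $\bu\in P_a$ by \eqref{eq:bound}. By finite speed of propagation, $u$ coincides on $\Gamma$ with the polynomial of the corresponding chain.

If $a=0$, the elements of $P_0$ have finite energy, and they give non radiative solutions by Lemma \ref{l:poly}. By \eqref{eq:tilde}, $\Eb_0^{1/2}$ is a continuous seminorm on $\Ec_0$. Since it vanishes on $P_0$, the reverse of \eqref{eq:bound} holds.
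\end{proof}

\begin{proof}[Proof of Theorem \ref{th:crit}]
That (1) implies (2) is \eqref{eq:bound}. Assume (2) and let $(p_0,p_1)\in P_a$. If $a=0$, these data are non radiative, hence zero. If $a>0$, let $u_\delta$ solve \eqref{eq:w} with data $\bv_\delta$. It coincides with $\sum t^ip_i$ for $r>|t|+2\delta$. By \eqref{eq:tilde} and Lemma \ref{l:poly},
\[
\|\bv_\delta\|_{\Ec_a}^2\lesssim\Eb_a(u_\delta)\lesssim\delta^{2a}\|\bv_\delta\|_{\Ec_0}^2\to0 .
\]
Thus $(p_0,p_1)=0$, and (1) holds.

Next, we claim that
\begin{equation}\label{eq:iff}
P_a\ne\{0\}\iff N_{k+a}\ne\{0\}\text{ for some integer }k\ge0 .
\end{equation}
If $p_k$ is the last nonzero term of a chain, then $p_k\in N_{k+a}$. Conversely, let $k$ be minimal such that $N_{k+a}\neq\{0\}$. Pick $p_k\in N_{k+a}\setminus\{0\}$ and set $p_i=0$ for $i>k$. By Lemma \ref{l:H}, $H:W_{i+a}\to L_{i+a}$ is invertible for $0\le i<k$, so we can solve \eqref{eq:chain} downwards. A chain is determined by $(p_0,p_1)$, so this pair is not zero. This proves \eqref{eq:iff}.

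By Lemma \ref{l:H}, we may replace $N_{k+a}$ by $N_{-k-a}$ in \eqref{eq:iff}. Use the parameter $\beta=1-b-d/2$ instead of $b$. The condition $r^{b-1}\varphi\in L^2$ becomes $\int|\varphi|^2r^{-2\beta-d}dx<\infty$, and $\Sigma$ becomes the set of integers outside $(2-d,0)$. The values $\beta=k+a+1-d/2$, $k\ge0$, meet exactly the components $(2-d,0)$ and $(m,m+1)$, $m\ge0$. These contain respectively $-1/2$ and $m+1/2$. Hence, by Lemma \ref{l:H} again, $P_a\ne\{0\}$ if and only if, for some $m\ge-1$, there is $\varphi\neq0$ which satisfies the integral condition in \eqref{eq:phi} and solves $H\varphi=0$ away from $0$.

For such a $\varphi$, the Cauchy--Schwarz inequality gives $\delta^{-2}\int_{r<2\delta}|\varphi|\lesssim\delta^{m+d-3/2}\to0$. Testing the equation against $\zeta(\cdot/\delta)$ times a test function, we see that $H\varphi=0$ holds on $\R^d$. As $\varphi\in L^2_{loc}$, we get $\varphi\in H^2_{loc}(\R^d)$. So (1) and (3) are equivalent.
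\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Call a chain \emph{regular} if its terms are in $H^2_{loc}(\R^d)$. The equations in \eqref{eq:chain} then hold on $\R^d$. We first show that a regular chain has $(p_0,p_1)\in Z_a$. Otherwise its last nonzero term $p_k$ has $k\ge2$, and
\[
Hp_k=0,\qquad Hp_{k-2}=-k(k-1)p_k .
\]
Multiply the second equation by $(1-\zeta(\cdot/\rho))\overline{p_k}$ and integrate by parts. Since $p_i\in W_{i+a}$,
\[
\int(1-\zeta(\cdot/\rho))|p_k|^2\lesssim\frac1\rho\int_{\rho<r<2\rho}\big(|\nabla p_{k-2}||p_k|+|p_{k-2}||\nabla p_k|\big)\lesssim\rho^{2-2k-2a}.
\]
Letting $\rho\to\infty$ gives $p_k=0$, a contradiction.

\medskip

1) The projection of a chain on a spherical harmonic is again a chain. So it suffices to show that a nonzero chain carried by one harmonic, of degree $l$, is regular. In the variables of Lemma \ref{l:lap}, $Hp=0$ becomes
\[
q''=(\nu_l^2+e^{2\sigma}V)q,
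\]
where $e^{2\sigma}V$ is integrable in $\sigma$. At each end of the line, there is thus a basis of solutions asymptotic to $e^{\pm\nu_l\sigma}$.

Let $p_k$ be the last nonzero term. As $e^{(k+a)\sigma}q_k$ is square integrable at $+\infty$, we have $\nu_l>k+a$. Let $i\le k$, and assume that $p_{i+2}$ is $H^2$ near $0$. Solving a Dirichlet problem in a small ball, we find an $H^2$ solution $\tilde p$ of $H\tilde p=-(i+1)(i+2)p_{i+2}$ near $0$, carried by the same harmonic. The difference $p_i-\tilde p$ corresponds to a solution $q$ of the differential equation above, and $e^{(i+a)\sigma}q$ is square integrable at $-\infty$. Since $i+a<\nu_l$, $q$ has no component along $e^{-\nu_l\sigma}$. So $p_i-\tilde p=O(r^l)$, its singularity is removable, and $p_i$ is $H^2$ near $0$. We conclude by downward induction.

\medskip

2) Let $(p_i)$ and $(p_i')$ be chains at $x_0$ and at $x_1$ with the same first two terms. By \eqref{eq:chain}, $p_i=p_i'$ outside $\{x_0,x_1\}$ for every $i$. As $p_i'$ is $H^2$ near $x_0$, the chain $(p_i)$ is regular. Thus $P_a(x_0)\cap P_a(x_1)=Z_a$. Finally, the distance to the intersection of two finite dimensional subspaces is bounded by a constant times the sum of the distances to each of them. So \eqref{eq:two} follows from \eqref{eq:bound}.
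\end{proof}

\section{Proof of Theorem \ref{th:ex} and of Corollary \ref{cor:jost}}\label{s:ex}

We look for a solution of linear growth which vanishes to second order at some point. We force such a point with two linked sets. This device comes from the construction of critical points for the conductivity equation \cite{BMN,ABD}.

\begin{proof}[Proof of Theorem \ref{th:ex}]
In this proof $x=(x_1,\dots,x_d)$. Let $V\in C_c^\infty$, $V\ge0$. By the Lax--Milgram lemma, there are unique solutions $g$ and $\psi$ of $Hg=H\psi=0$ such that $g-1$ and $\psi-x_1$ are in $\dot H^1$. These two differences are smooth, and harmonic near infinity. So they are $O(r^{2-d})$, with gradients $O(r^{1-d})$. By the maximum principle, $g>0$. If $V$ is supported in $\{|x_1|\le3\}$, then $H(3\pm(\psi-x_1))=V(3\mp x_1)\ge0$, and therefore
\begin{equation}\label{eq:psi}
|\psi-x_1|\le3 .
\end{equation}

\emph{Step 1: Prescribing the sign of $\psi$ on two linked spheres.}

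Consider
\begin{align*}
C_+&=\{x_1^2+x_2^2=1,\ x_3=\dots=x_d=0\},\\
C_-&=\{x_2=0,\ (x_1+1)^2+x_3^2+\dots+x_d^2=1\}.
\end{align*}
The circle $C_+$ crosses the flat ball bounded by $C_-$ exactly once, transversally. So it is not contractible in $\R^d\setminus C_-$. The sets
\[
A_+=C_+\cup[1,3]e_1\cup\{x_1\ge3\},\qquad A_-=C_-\cup[-3,-2]e_1\cup\{x_1\le-3\}
\]
are connected and at positive distance from each other. Let $\Omega_\pm$ be their open $\delta$-neighbourhoods, where $\delta<1$ is so small that $\overline{\Omega}_+$ and $\overline{\Omega}_-$ are at positive distance. Choose a smooth $\chi\ge0$ whose zero set is $\overline\Omega_+\cup\overline\Omega_-$. Choose $\theta\in C_c^\infty$, $\theta\ge0$, equal to $1$ near $0$. Let
\[
V_L(x)=L\,\chi(x)\,\theta(x/L),
\]
and let $\psi_L$ be the corresponding solution. We claim that, for some $L$,
\begin{equation}\label{eq:sign}
\psi_L>0\text{ on }C_+,\qquad\psi_L<0\text{ on }C_- .
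\end{equation}

For a real test function $\phi$, we have
\[
\int\big(|\nabla(\phi\psi_L)|^2+V_L\phi^2\psi_L^2\big)=\int\psi_L^2|\nabla\phi|^2,
\]
which is bounded by \eqref{eq:psi}. So along a sequence $L\to\infty$, $\psi_L$ converges in $L^2_{loc}$ to a function $\psi_\infty$ which satisfies \eqref{eq:psi} and vanishes on $\{\chi>0\}$. In $\Omega_\pm$ the $\psi_L$ are harmonic, so the convergence is locally uniform there and $\psi_\infty$ is harmonic.

Since $V_L\ge0$, the function $\max(-\psi_L,0)$ is subharmonic. So is its limit $h=\max(-\psi_\infty,0)$. As $h$ vanishes outside $\overline\Omega_+\cup\overline\Omega_-$, the function $h\one_{\overline\Omega_+}$ is subharmonic on $\R^d$ as well. By \eqref{eq:psi}, it is bounded and supported in $\{|x_1|\le3\}$. Its averages over large balls tend to $0$, so it vanishes by the mean value inequality. Thus $\psi_\infty\ge0$ in $\Omega_+$. Since $\psi_\infty>0$ for $x_1>3$ and $\Omega_+$ is connected, $\psi_\infty>0$ in $\Omega_+$. In the same way, $\psi_\infty<0$ in $\Omega_-$. This proves \eqref{eq:sign} for some large $L$, which we now fix.

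\bigskip

\emph{Step 2: Existence of a critical point.}

Let $w=\psi/g$. Then $\nabla w\to e_1$ at infinity. Assume that $w$ has no critical point. The vector field $\nabla w/|\nabla w|^2$ is then smooth and bounded, and its flow $\Phi_s$ satisfies $w\circ\Phi_s=w+s$. By \eqref{eq:sign}, $\Phi_s(C_+)$ stays in $\{w>0\}$ for $s\ge0$. For $s$ large, the image by $\Phi_s$ of the disc bounded by $C_+$ also lies in $\{w>0\}$. Hence $C_+$ is contractible in $\{w>0\}$, which is contained in $\R^d\setminus C_-$. This is a contradiction.

\bigskip

\emph{Step 3: Conclusion.}

Let $\bar x$ be a critical point of $w$, and let $\varphi=\psi-w(\bar x)g=g\,(w-w(\bar x))$. Then $H\varphi=0$, $\varphi$ is unbounded, and $|\varphi(x)|\lesssim\min(|x-\bar x|^2,|x-\bar x|)$. So $\varphi$ is a nonzero solution of \eqref{eq:phi} with $x_0=\bar x$ and $m=1$. We translate $V$ to get $\bar x=0$. The other statements follow from Theorems \ref{th:crit} and \ref{th:main}.
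\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jost}]
We use the following facts from the Lax--Phillips theory \cite[Chapter VI]{LP}. For $d=3$ and $V\in C_c^\infty$, $V\ge0$, every solution of \eqref{eq:w} is asymptotic in energy to free waves $S_0\bv^\pm$ as $t\to\pm\infty$. The maps $\bu\mapsto G^\pm=\mathcal R^+\bv^\pm$ are bijections onto $L^2(\R\times\mathbb S^2)$. The operator $\Sc:G^-\mapsto G^+$ is unitary and commutes with translations in $s$, and its Fourier multiplier is the scattering matrix.

Here $M=-1$, so $\mathcal R^-=J\mathcal R^+$ by \eqref{eq:sym}. This has two consequences. First,
\[
E_{ext,0}(u)=\|G^+\|_{L^2(s>0)}^2+\|G^-\|^2_{L^2(s<0)} .
\]
Second, changing $u(t)$ into $u(-t)$ changes $G^\pm$ into $JG^\mp$, so that $\Sc=J\Sc^{-1}J=J\Sc^*J$.

By Theorems \ref{th:crit} and \ref{th:main}, there is a nonzero non radiative solution. It gives $G^-\ne0$, supported in $\{s\ge0\}$, such that $\Sc G^-$ is supported in $\{s\le0\}$.

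Assume that $S$ has a canonical factorization. By the Paley--Wiener theorem, $\Sc$ is the product of two invertible operators $\Sc_1$ and $\Sc_2$, where $\Sc_1^{\pm1}$ preserve $L^2(s<0)$ and $\Sc_2^{\pm1}$ preserve $L^2(s>0)$. If $\Sc=\Sc_2\Sc_1$, then $\Sc=(J\Sc_1^*J)(J\Sc_2^*J)$, and $J\Sc_j^*J$ has the same support properties as $\Sc_j$. So we may assume that $\Sc=\Sc_1\Sc_2$. Then $\Sc_2G^-=\Sc_1^{-1}\Sc G^-$ is supported both in $\{s\ge0\}$ and in $\{s\le0\}$. Hence $G^-=0$, a contradiction.
\end{proof}

\appendix

\section{A weighted inequality for the Hilbert transform}

Let $\mathcal HG(s)=\frac1\pi\,\mathrm{p.v.}\int\frac{G(s')}{s-s'}ds'$.

\begin{lem}\label{l:hilb}
Let $0<a<1/2$ and $G\in L^2(\R)$. Then
\[
\int_\R|s|^{2a}|G|^2ds\lesssim\int_0^\infty s^{2a}|G|^2ds+\int_{-\infty}^0|s|^{2a}|\mathcal HG|^2ds .
\]
\end{lem}

\begin{proof}
Assume that the right hand side is finite. For $s>0$, let $g(s)=G(-s)$. Then $\mathcal HG(-s)=-B_1G(s)-B_2g(s)$, where
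\[
B_1G(s)=\frac1\pi\int_0^\infty\frac{G(s')}{s+s'}ds',\qquad B_2g(s)=\frac1\pi\,\mathrm{p.v.}\int_0^\infty\frac{g(s')}{s-s'}ds'.
\]
The Mellin transform $\tilde f(z)=\int_0^\infty f(s)s^{z-1}ds$ identifies $L^2(s^{2c}ds)$ with $L^2$ of the line $\operatorname{Re}z=\frac12+c$. For $0<\operatorname{Re}z<1$, it turns $B_1$ and $B_2$ into the multiplications by $1/\sin\pi z$ and $-\cot\pi z$. In particular, $B_1$ is bounded on $L^2$ and on $L^2(s^{2a}ds)$. So $f=B_2g$ belongs to both spaces, and it remains to prove that $\|s^ag\|_{L^2}\lesssim\|s^af\|_{L^2}$.

By the Paley--Wiener theorem, $\tilde f$ is in the Hardy space of the strip $\frac12<\operatorname{Re}z<\frac12+a$. On the left boundary, $\tilde g=-\tan(\pi z)\tilde f$. For $\delta>0$, define $g_\delta$ by
\[
\tilde g_\delta(z)=-\frac{z-\frac12}{z-\frac12+\delta}\,\tan(\pi z)\,\tilde f(z).
\]
The factor in front of $\tilde f$ is holomorphic and bounded in the strip, since the pole at $z=\frac12$ is cancelled. On the right boundary, it is bounded uniformly in $\delta$. Hence $\|s^ag_\delta\|_{L^2}\lesssim\|s^af\|_{L^2}$, uniformly in $\delta$. By dominated convergence on the left boundary, $g_\delta\to g$ in $L^2$ as $\delta\to0$. Fatou's lemma ends the proof.
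\end{proof}

\end{document}
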